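\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\orb}{\pi_1^{\mathrm{orb}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Buildings, valuations and the Green-Lazarsfeld set in higher rank.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

This paper concerns the irreducible representations of a K\"ahler group with non-zero first cohomology, in every rank and in every characteristic. We begin with the definitions.

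Fix a finitely generated group $\Gamma$ and an algebraically closed field $K$. An irreducible representation $\rho:\Gamma\to\GL_r(K)$ is \emph{exceptional} when $H^1(\Gamma,\rho)\neq0$, that is, when some affine action on $K^r$ with linear part $\rho$ has no fixed point. The conjugacy classes of these representations form the \emph{Green-Lazarsfeld set of rank $r$}, written $E^1_r(\Gamma,K)$. For $k\geq1$, the subset where $\dim H^1\geq k$ is written $E^1_{r,k}(\Gamma,K)$. As in [Ba], we call $\rho$ \emph{integral} if all its traces are integral over the image of $\Z$ in $K$.

K\"ahler manifolds will be compact and connected. A \emph{fibration} of such a manifold $X$ is a surjective holomorphic map $F:X\to S$, with connected fibers, onto a normal projective variety of positive dimension. We write $\orb(F)$ for the quotient of $\pi_1(X)$ by the image of the fundamental group of a general fiber. When $S$ is a curve, this is the group of the orbifold defined by the multiple fibers.

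For $\Gamma=\pi_1(X)$ the rank one case is known. Over $\C$ it was settled, following Green and Lazarsfeld [GL], by Beauville [Be], Simpson [Si3] and Campana [Ca]. Delzant [De] proved that in any characteristic, all but finitely many exceptional characters come from a finite list of fibrations over hyperbolic 2-orbifolds, and that the remaining ones are torsion. We extend his theorem to all ranks.

\paragraph{Theorem}\emph{Let $X$ be a K\"ahler manifold, $\Gamma=\pi_1(X)$ and $r\geq1$. There are finitely many fibrations $F_i:X\to S_i$ with $\dim S_i\leq r$, and an integer $\nu$, such that for every algebraically closed field $K$ and every $k\geq1$,
\[
E^1_{r,k}(\Gamma,K)=\Phi\ \cup\ \bigcup_i F_i^*E^1_{r,k}(\orb(F_i),K),
\]
where the set $\Phi$ has at most $\nu$ elements. In positive characteristic the elements of $\Phi$ have finite image. In characteristic $0$ they are integral, defined over $\overline\Q$, and underlie a polarized complex variation of Hodge structure for every embedding $\overline\Q\to\C$. The bound $\dim S_i\leq r$ is optimal for every $r$ and every $K$.}

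\paragraph{Remarks}a) For $r=1$ the $S_i$ are curves, and $\Phi$ consists of torsion characters by Kronecker's theorem. This is the theorem of [De]. For general $r$ it follows, for instance, that $E^1_r(\Gamma,K)$ is finite if $b_2(X)=1$ and $r<\dim X$.

b) For a given non-integral exceptional representation, the dimension of the base is at most the rank of the Zariski closure of the image, and all the cocycles descend with the representation (Theorem \ref{single}).

c) Curves do not suffice, even on finite covers. In every positive characteristic the dimension $r$ is needed for some representations which are Zariski dense in $\GL_r$. In characteristic $0$, a dimension at least $r-1$ is needed for some representations of rank at most $r$ with connected Zariski closure (Proposition \ref{elliptic}). For this restricted class we do not decide between $r-1$ and $r$. Nor do we compute the sets attached to bases of dimension greater than one.

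\paragraph{}
Several earlier results are close to this one. Tran [Tr] describes the components of the complex jump loci of rank two of a projective manifold, using the classification of Corlette and Simpson [CS]. Liu and Suciu [LS] study, over any field, the twists of one fixed representation by characters. Our model is the factorization theorem of Katzarkov [Ka] and Zuo [Zu1], [Zu2]: an unbounded Zariski dense representation in a \emph{simple} $p$-adic group virtually factors through a variety whose dimension is at most the rank of the group. That statement fails for reductive groups, as the characters of a simple abelian variety show. The main observation here is that a non-trivial cocycle can replace simplicity. Like these authors we use the harmonic maps of Gromov and Schoen [GS], and a Lefschetz theorem of the kind found by Simpson [Si4] for one holomorphic form and by Eyssidieux [Ey] for several.

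Paragraph 2 is algebraic, and deals with the normal subgroups of a group acting on an affine space. Paragraph 3 proves the Lefschetz theorem in the form we need. Paragraph 4 contains the proof of the main theorem and the examples.

\section{From an affine action to normal subgroups.}

\subsection{Integrality and local fields.}

A \emph{local field} $L$ is a finite extension of $\Q_p$ or of $\mathbb F_p((s))$. A group acting linearly on a finite dimensional $L$-vector space is \emph{bounded} if it preserves a lattice. A representation of a finitely generated group is defined over a finitely generated field, and its space of cocycles commutes with field extensions. So we may change the field as follows.

\begin{lemma}\label{local}
Let $K_0$ be a finitely generated field and let $\rho:\Gamma\to\GL_r(K_0)$ be non-integral. Then $\rho$ is unbounded for some embedding of $K_0$ in a local field.
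\end{lemma}

\begin{proof}
Let $t$ be a non-integral trace. The field generated by $t$ is a number field or a rational function field, and in both cases it embeds in a local field with $|t|>1$. Local fields have infinite transcendence degree. Hence this embedding extends to $K_0$ after a finite extension of the target.
\end{proof}

\subsection{Finitely generated normal subgroups.}

In this section, modules are finite dimensional over a local field $L$. In rank one, the next statement is the argument on fixed subtrees of [De, \S4.3].

\begin{proposition}\label{normal}
Let $V$ be an irreducible unbounded $\Gamma$-module with $H^1(\Gamma,V)\neq0$. Let $N$ be a finitely generated normal subgroup which is bounded on $V$. Then $N$ acts trivially on $V$, and every cocycle $\Gamma\to V$ vanishes on $N$.
\end{proposition}

\begin{proof}
Let $\rho$ be the linear action and $\theta$ any cocycle which is not a coboundary. Put
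\[
\alpha(g)=\begin{pmatrix}\rho(g)&\theta(g)\\0&1\end{pmatrix}.
\]
It is enough to show that $\alpha(N)=1$. Some $N$-invariant lattice of $V$ contains the values of $\theta$ on a finite generating set of $N$, so $\alpha(N)$ is bounded. Let $\mathcal A$ be the $L$-algebra spanned by $\alpha(N)$. The span of $\alpha(N)$ over the valuation ring is a lattice in $\mathcal A$, and it is invariant under conjugation by $\alpha(\Gamma)$.

Let $J$ be the space of $v\in V$ such that $\left(\begin{smallmatrix}0&v\\0&0\end{smallmatrix}\right)\in\mathcal A$. Conjugation by $\alpha(g)$ sends $v$ to $\rho(g)v$. So $J$ is a bounded submodule of $V$, and $J=0$. Thus $\mathcal A$ acts faithfully, through the diagonal blocks, on $V\oplus L$. This $N$-module is semisimple by Clifford's theorem. Hence $\mathcal A$ is a semisimple algebra, $\alpha|_N$ splits, and $N$ fixes a point of the affine space.

The fixed points of $N$ form a $\Gamma$-invariant affine subspace. It is not a single point, because $\theta$ is not a coboundary. By irreducibility it is the whole space.
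\end{proof}

\begin{definition}
A $\Gamma$-module is \emph{admissible} if it is a direct sum of irreducible modules, each of which is either trivial, or unbounded with non-zero $H^1$.
\end{definition}

In particular, a bounded admissible module is trivial.

\begin{lemma}\label{adm}
Let $V$ be an admissible $\Gamma$-module.

a) If $\Gamma'$ is finitely generated and $\Gamma'\to\Gamma$ has normal image, then $V$ is admissible for $\Gamma'$.

b) If some finitely generated normal subgroup $N$ with $\Gamma/N$ abelian is bounded on $V$, then $\Gamma$ acts trivially.
\end{lemma}

\begin{proof}
We may assume that $V$ is irreducible and non-trivial.

a) Let $N$ be the image. If it is bounded, it acts trivially by Proposition \ref{normal}. Otherwise $V^N=0$, so $H^1(\Gamma,V)$ injects in $H^1(N,V)$. The $N$-module $V$ is a sum of irreducible modules which are conjugate under $\Gamma$. One of them is unbounded and one has non-zero $H^1$, so all have both properties. Finally, inflation from $N$ to $\Gamma'$ is injective on $H^1$.

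b) By Proposition \ref{normal}, $V$ is a module over the abelian group $\Gamma/N$ and $H^1(\Gamma/N,V)\neq0$. If $g$ acts non-trivially, then $g-1$ is an automorphism of $V$ which induces zero in cohomology. This is absurd.
\end{proof}

\section{Systems of holomorphic one-forms.}

Two standard facts will be used repeatedly. A surjective holomorphic map between compact connected manifolds has an image of finite index on fundamental groups. For a holomorphic map from a compact connected manifold $Y$, or a morphism from a smooth algebraic variety $Y$, the fundamental group of a component of a general fiber has finitely generated normal image in $\pi_1(Y)$. Both hold because the map is a fiber bundle over a Zariski open subset of its image.

\subsection{A Lefschetz theorem.}

Let $a:Y\to A$ be a holomorphic map from a K\"ahler manifold to a compact complex torus. Replacing $A$ by a subtorus, we always assume that the differences of points of $a(Y)$ generate $A$. For a holomorphic one-form $\eta$ on $A$, let $B_\eta$ be the largest subtorus on which $\eta$ vanishes, and let $a_\eta:Y\to A/B_\eta$ be the induced map.

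If $Z\subset Y$ is an irreducible analytic set, the subtorus generated by $a(Z)-a(Z)$ is the image of a power of $Z$ under an alternating sum. Therefore
\begin{equation}\label{contract}
\eta\text{ vanishes on the smooth part of }Z\ \Longrightarrow\ a_\eta(Z)\text{ is a point.}
\end{equation}
In particular, we can identify forms on $A$ with their pull-backs to $Y$.

A \emph{system} is a real subspace $\V\subset H^0(A,\Omega^1)$ spanned by forms whose real parts have integral periods. We write $\ker\V\subset TY$ for the common kernel of its elements, and $\rk\V$ for the complex codimension of $\ker\V$ at a general point. Thus $\rk\V\leq\dim a(Y)$.

The next theorem is a variant, for real level sets in K\"ahler manifolds, of the theorems of [Si4] and [Ey]; see also [BBT, \S11].

\begin{theorem}\label{lef}
Let $\V$ be a system of rank $d\geq1$, with $\dim a(Y)=d+1$. Assume that:

(i) the complex span of $\V$ has dimension $d$;

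(ii) for every non-zero $\eta\in\V$, the differential $da_\eta$ is non-zero on $\ker\V$ at a general point.

\noindent Let $N\subset\pi_1(Y)$ be the common kernel of the periods of $\re\V$. Then there is a smooth map $M\to Y$ from a compact connected manifold such that $\re\V$ vanishes on $M$ and $\pi_1(M)$ maps onto $N$.
\end{theorem}

\begin{proof}
Choose a basis $\eta_1,\dots,\eta_m$ of $\V$ whose real parts have integral periods, and put $\eta_\lambda=\sum\lambda_j\eta_j$ for $\lambda\in\R^m$. Let $\tilde Y$ be the universal cover, $\hat Y=\tilde Y/N$, and let $h:\hat Y\to\R^m$ be a primitive of $(\re\eta_j)$. The periods are discrete, so $h$ is proper. We identify real $(1,1)$-forms with Hermitian forms, write $\Lev$ for the Levi form, and put $\kappa=\sum|\eta_j|^2$. We shall apply Morse theory to $|h-c|^2$ for a suitable $c$.

\medskip\noindent\emph{Step 1: functions with logarithmic poles.}
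Let $\lambda\neq0$, and let $\beta$ be the pull-back of a flat K\"ahler metric on $A/B_{\eta_\lambda}$. By (ii), the closed semipositive form $\kappa+\beta$ is positive at a general point of $W=a(Y)$. On a K\"ahler desingularization of $W$, its class is therefore nef with positive top self-intersection. By [DP, Theorems 2.12 and 3.2], such a class contains a K\"ahler current with analytic singularities. Write this current as $\kappa+\beta+\Lev\varphi$.

Outside a proper analytic subset of $W$, the space $W$ is smooth, the desingularization is an isomorphism, and $a$ is a submersion. We add to $\varphi$ a small multiple of a quasi-plurisubharmonic function with logarithmic poles along the preimage of this subset [DP, Lemma 2.1]. Pulling back and resolving, we obtain a modification $Y'\to Y$, which is an isomorphism outside a simple normal crossing divisor $D$, and a smooth function $\varphi$ on $Y'\setminus D$, such that
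\begin{gather}
\varphi=\sum_{i\leq l}c_i\log|z_i|^2+\text{smooth, with }c_i>0,\text{ where }D=\{z_1\cdots z_l=0\};\label{poles}\\
\kappa+\beta+\Lev\varphi\text{ is semipositive of rank }d+1\text{ at every point of }Y'\setminus D.\label{positive}
\end{gather}
We make one such choice for each subtorus $B_{\eta_\lambda}$. This gives countably many pairs $(Y',D)$. Put $\hat Y'=Y'\times_Y\hat Y$.

\medskip\noindent\emph{Step 2: choice of the center.}
Let $f_c=|h-c|^2$. The divisor $D$ stratifies $\hat Y'$, its complement being the open stratum. Call a point \emph{$D$-critical} if it is critical for the restriction of $f_c$ to its stratum.

Consider the triples $(c,y,y')$ such that $y$ and $y'$ are $D$-critical, $f_c(y)=f_c(y')$, and $h(y)\neq h(y')$. They form a semianalytic set. It is a countable union of submanifolds, on each of which $y$ and $y'$ stay in fixed strata. On such a submanifold, differentiating $f_c(y)=f_c(y')$ gives
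\[
\langle h(y)-h(y'),dc\rangle=0 .
\]
So the projection to $c$ is nowhere a submersion, and its image has measure zero by Sard's theorem.

By (i), $h$ is a submersion at a general point. We can therefore fix a regular value $c$ in the image of $h$ such that, for all the pairs $(Y',D)$, \emph{two $D$-critical points on the same level of $f=f_c$ have the same image under $h$}.

\medskip\noindent\emph{Step 3: lowering a path.}
Let $t>0$ and let $x,x'\in\tilde Y$ lie in $\{f<t\}$. Suppose that they can be joined in $\{f<t+\delta\}$ for every $\delta>0$. We claim that they can be joined in $\{f<t\}$.

If $t$ is a regular value, the gradient flow proves this. Otherwise let $\lambda\neq0$ be the value of $h-c$ at a critical point of level $t$, and take the corresponding $Y',D,\beta,\varphi$. Let $Q\subset\hat Y'$ be the compact set of $D$-critical points of level $t$. By Step 2, $h-c=\lambda$ on $Q$.

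As $\partial f=\eta_{h-c}$, the image of $Q$ in $Y'$ lies in the zero set of $\eta_\lambda$, viewed as a section of $\Omega^1(\log D)$. The form $\eta_\lambda$ vanishes on the smooth part of each component of this analytic set. By \eqref{contract}, $a_{\eta_\lambda}$ maps it to a finite set. Hence there is a smooth function $\psi$ on $Y'$ with $\Lev\psi=\beta$ near $Q$. We normalize it so that $\varphi+\psi\leq0$.

For $C,\varepsilon>0$, put
\[
g=-e^{-Cf},\qquad g_\varepsilon=g-\varepsilon(\varphi+\psi).
\]
Then $g_\varepsilon\geq g$, and
\[
\Lev g=Ce^{-Cf}\bigl(\tfrac12\kappa-C|\eta_{h-c}|^2\bigr).
\]
Complete $\eta_\lambda$ to a basis $\eta_\lambda,\xi_2,\dots,\xi_d$ of the complex span of $\V$. Let $T'$ be the common kernel of the $\xi_i$; at each point its codimension is at most $d-1$. On $T'$ each $\eta_j$ is a constant multiple of $\eta_\lambda$. So, on $T'$, the form $\kappa$ is a constant multiple of $|\eta_\lambda|^2$, and $|\eta_{h-c}|\geq\frac12|\eta_\lambda|$ near $Q$. We can thus fix $C$, $\varepsilon_0>0$ and an open neighborhood $U$ of $Q$ on which $\Lev\psi=\beta$ and $\Lev g|_{T'}\leq-\varepsilon_0\kappa$. For $\varepsilon\leq\varepsilon_0$ we get
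\[
\Lev g_\varepsilon\leq-\varepsilon(\kappa+\beta+\Lev\varphi)\quad\text{on }T',\text{ over }U\setminus D .
\]
By \eqref{positive}, $\Lev g_\varepsilon$ has at least two negative eigenvalues at every point of $U\setminus D$.

Move $x$ and $x'$ slightly, off the image of $D$. The $D$-critical values are discrete, because $f$ is proper and real analytic on the closure of each stratum. Choose $\delta$ such that $t$ is the only one in $[t-\delta,t+\delta]$ and $f(x),f(x')<t-\delta$. Put $s_\pm=-e^{-C(t\pm\delta)}$. The set $\{g_\varepsilon\leq s_+\}$ is compact in $\hat Y'\setminus D$.

For small $\varepsilon$, the critical points of $g_\varepsilon$ with value in $[s_-,s_+]$ lie in $U$. To see this, let a sequence of them converge to $y\in\hat Y'$ as $\varepsilon\to0$, and use coordinates \eqref{poles} centered at $y$. Along the sequence,
\[
\frac{\partial g}{\partial z_i}=\frac{\varepsilon c_i}{z_i}+O(\varepsilon)\quad(i\leq l),\qquad
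\frac{\partial g}{\partial z_i}=O(\varepsilon)\quad(i>l).
\]
The second equation shows that $y$ is $D$-critical. The first gives $|z_i|\geq\mathrm{const}\cdot\varepsilon$, so that $\varepsilon(\varphi+\psi)\to0$. Hence $g(y)\in[s_-,s_+]$, and $y\in Q$.

Now join $x$ to $x'$ in $\{f<t+\delta\}$ by a path avoiding the image of $D$, and project it to $\hat Y'\setminus D$. For small $\varepsilon$ the path lies in $\{g_\varepsilon<s_+\}$ and its ends lie in $\{g_\varepsilon<s_-\}$. Approximate $g_\varepsilon$ in the $C^2$ topology by a Morse function. At its critical points between these levels, the Levi form is still negative on a complex plane. Their index is therefore at least $2$: otherwise the Hessian would be positive on a real hyperplane, which contains a complex line of that plane. Attaching cells of dimension at least $2$ gives a $1$-connected pair. So the path is homotopic, with fixed ends, to a path in $\{g_\varepsilon<-e^{-Ct}\}\subset\{f<t\}$. Lifting the homotopy to $\tilde Y$ proves the claim.

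\medskip\noindent\emph{Step 4: conclusion.}
Let $R>0$, and take two points of $\{f<R\}\subset\tilde Y$. Let $t$ be the infimum of the $t'\geq R$ for which they can be joined in $\{f<t'\}$. By Step 3 they can be joined in $\{f<t\}$. A path is compact, so $t=R$. Hence $\{f<R\}$ is connected in $\tilde Y$.

For small $R$, the subset $\{f<R\}$ of $\hat Y$ is the product of a ball and the compact manifold $M=h^{-1}(c)$. Therefore $M$ is connected and $\pi_1(M)$ maps onto $\pi_1(\hat Y)=N$.
\end{proof}

\subsection{Systems controlling a representation.}

\begin{definition}
A system $\V$ \emph{controls} a $\pi_1(Y)$-module $V$ if $\pi_1(M)$ is bounded on $V$ for every smooth map $M\to Y$, with $M$ compact and connected, such that $\re\V$ vanishes on $M$.
\end{definition}

This property is kept when $\V$ is enlarged, and under holomorphic pull-back.

\begin{proposition}\label{induction}
Let $V$ be an admissible module controlled by $\V$, and suppose that $\rk\V<\dim a(Y)$. Then there is a holomorphic map $Z\to Y$ from a K\"ahler manifold such that $a(Z)$ is not a point and $\pi_1(Z)$ acts trivially on $V$.
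\end{proposition}

\begin{proof}
We use induction on $\dim Y$. The forms whose real parts have integral periods span $H^0(A,\Omega^1)$. Adding them to $\V$ one at a time, we may assume that $d=\rk\V=\dim a(Y)-1$.

If $d=0$, then $V$ is bounded, hence trivial. If $d\geq1$ and conditions (i) and (ii) hold, Theorem \ref{lef} shows that $N$ is finitely generated and bounded, so $V$ is trivial by Lemma \ref{adm}b). In both cases we take $Z=Y$.

In the remaining cases there is a non-constant meromorphic map $q$ on $Y$ whose differential vanishes on $\ker\V$ at a general point. If (ii) fails for $\eta$, take $q=a_\eta$. If (i) fails, we use the argument of Castelnuovo and de Franchis. Choose generically independent $\eta_1,\dots,\eta_d\in\V$, and $\eta\in\V$ outside their complex span. Then $\eta=\sum q_i\eta_i$, where the meromorphic functions $q_i$ are not all constant. From $\sum dq_i\wedge\eta_i=0$ we get $dq_i\wedge\eta_1\wedge\dots\wedge\eta_d=0$, and we take for $q$ a non-constant $q_i$.

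Blow up $Y$ to make $q$ holomorphic, and let $Y_1$ be a component of a general fiber. By Lemma \ref{adm}a), $V$ is admissible for $\pi_1(Y_1)$. At a general point of $Y_1$ we have $\ker da\subsetneq\ker\V\subset TY_1$. So the hypotheses hold on $Y_1$, which has smaller dimension.
\end{proof}

\section{Representations of K\"ahler groups.}

From now on, $X$ is a K\"ahler manifold and $\Gamma=\pi_1(X)$.

\subsection{Harmonic maps to buildings.}

Let $L$ be a local field and $G\subset\GL_r$ a connected split reductive group over $L$. Let $\rho:\Gamma\to G(L)$ be a representation whose image lies in no proper parabolic $L$-subgroup, and put $V=L^r$.

The extended Bruhat-Tits building $\mathcal B$ of $G$ is the product of the building of the adjoint group and a Euclidean space. A subgroup of $G(L)$ is bounded if and only if it fixes a point of $\mathcal B$. The weights of $V$ define affine functions $w_1,\dots,w_r$ on each apartment, up to order and addition of integers. The polynomial
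\[
P_x(T)=\prod_j\bigl(T-e^{2\pi i\,w_j(x)}\bigr)
\]
depends only on the $G(L)$-orbit of $x\in\mathcal B$. We use the CAT(0) metric given by $\sum dw_j^2$ on apartments.

We need the following results of Gromov and Schoen [GS, \S\S6--7]. For existence under the sole assumption that no point at infinity is fixed, see [KS, \S2]. On the Euclidean factor one uses primitives of harmonic one-forms.

\smallskip
\emph{There are a locally Lipschitz equivariant map $u:\tilde X\to\mathcal B$ and a closed invariant set $\Sigma$ of Hausdorff codimension at least $2$ such that, near each point outside $\Sigma$, the map $u$ takes its values in an apartment and the $w_j\circ u$ are pluriharmonic.}
\smallskip

The forms $2\partial(w_j\circ u)$ make up a bounded multivalued holomorphic form, which extends across $\Sigma$. It becomes single valued on a normal ramified Galois cover $Y_0\to X$, with finite group $H$. There its branches $\eta_1,\dots,\eta_r$ are sections of the pull-back of $\Omega^1_X$, permuted by $H$. For this spectral cover see [Zu2], [Ey], or [Br, \S5], which treats K\"ahler manifolds and all local fields.

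Let $Y$ be an $H$-equivariant K\"ahler desingularization of $Y_0$, and let $\V$ be the real span of the $\eta_j$ on $Y$. Since $Y\to X$ is a Galois covering over a Zariski open set, the image of $\pi_1(Y)$ in $\Gamma$ is normal. We recall the proof of the following known properties.

\begin{lemma}\label{forms}
a) The forms $\re\eta_j$ have rational periods, and $\dim_\R\V\leq\rk G$.

b) $\V$ controls $V$.

c) Let $Z\to Y$ be a holomorphic map from a compact connected manifold. If $\pi_1(Z)$ is bounded on $V$, then all the $\eta_j$ vanish on $Z$.
\end{lemma}

\begin{proof}
Let $h:\tilde Y\to\R^r$ be a primitive of $(\re\eta_j)$. Let $\Omega\subset\tilde Y$ be the set of points which do not lie over $\Sigma$ and at which $Y\to X$ is \'etale. Its complement has Hausdorff codimension at least $2$, so $\Omega$ is connected and dense. Locally on $\Omega$ we have $w_j\circ u=h_j+\mathrm{const}$, after reordering.

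a) Choose $h$ so that these constants vanish near one point. By analytic continuation on $\Omega$, we have $P_u(T)=\prod(T-e^{2\pi ih_j})$ everywhere. The left side is invariant, so $\pi_1(Y)$ permutes the real analytic functions $e^{2\pi ih_j}$. The periods therefore lie in $\frac1{r!}\Z$. The $\eta_j$ satisfy the linear relations between the weights on an open set, hence everywhere. This bounds $\dim_\R\V$.

b) For every smooth path $\sigma:[0,1]\to\tilde Y$,
\[
d\bigl(u(\sigma(0)),u(\sigma(1))\bigr)\leq\operatorname{length}(h\circ\sigma).
\]
Indeed, we may assume that $\sigma$ lies in a chart. Almost every small translate of $\sigma$ is in $\Omega$ at almost all times, and then satisfies the inequality because $u$ is locally Lipschitz. We pass to the limit. Now if $\re\V$ vanishes on $M$, then $u$ is constant on $\tilde M$, and $\pi_1(M)$ fixes a point.

c) Let $b\in\mathcal B$ be fixed by $\pi_1(Z)$, and put $\phi=d(u,b)^2$. By the CAT(0) inequality, $d(\cdot,b)^2-\sum w_j^2$ is convex on each apartment. Hence $\phi-|h|^2$ is plurisubharmonic on $\Omega$. It is locally Lipschitz, and the complement of $\Omega$ has zero Hausdorff measure in codimension one, so it is plurisubharmonic on $\tilde Y$. On $\tilde Z$ the function $\phi$ is thus plurisubharmonic. It descends to $Z$, so it is constant. Then $-|h|^2$ is plurisubharmonic on $\tilde Z$, which forces $\sum|\eta_j|^2=0$ there.
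\end{proof}

\subsection{The fibration attached to a valuation.}

The map in the next proposition is the Katzarkov-Zuo reduction of $\rho$. Admissibility gives the two assertions about its base.

\begin{proposition}\label{reduction}
In the situation of 4.1, assume that $V$ is admissible. There is a surjective holomorphic map $F:X\to S$ with connected fibers, where $S$ is normal, projective, and of dimension at most $\rk G$, with the following property. For a holomorphic map $Z\to X$ from a compact connected manifold, $F(Z)$ is a point if and only if $\pi_1(Z)$ is bounded on $V$.
\end{proposition}

\begin{proof}
Let $A$ be the quotient of the Albanese torus of $Y$ by the largest subtorus on which all the $\eta_j$ vanish, and let $a:Y\to A$ be the natural map. It is $H$-equivariant. As in \eqref{contract}, $a$ contracts a compact connected manifold exactly when the $\eta_j$ vanish on it. By Lemma \ref{forms}, this happens exactly when its fundamental group is bounded.

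The $\eta_j$ vanish on the fibers of $Y\to Y_0$, so $a$ factors through $Y_0$ and induces a map $X\to A/H$. Let $F$ be its Stein factorization. The last assertion follows on replacing $Z$ by a desingularization of a component of $Z\times_XY$ which dominates $Z$.

By Lemma \ref{adm}a), $V$ is admissible for $\pi_1(Y)$. We have just seen that the conclusion of Proposition \ref{induction} is impossible. Therefore
\[
\dim S=\dim a(Y)=\rk\V\leq\rk G .
\]

It remains to prove projectivity. Put $W=a(Y)$, and let $B_0$ be the largest subtorus preserving $W$. By Ueno's theorem [Ue, Theorem 10.9], $W/B_0$ is projective. Let $W_1\subsetneq W$ be an analytic set outside which $W$ is smooth and $a$ is a submersion. Let $\Delta$ be the union of its components of codimension one. We claim that $\Delta$ is ample on a general fiber of $W\to W/B_0$.

Suppose not. An effective divisor on a torus which is not ample is invariant under a non-zero subtorus. There are countably many subtori, so a single non-zero $B_1\subset B_0$ works for general fibers. It then preserves $\Delta$. A general $B_1$-orbit $O\subset W$ misses $\Delta$ and meets $W_1$ in codimension at least $2$, so $\pi_1(O\setminus W_1)$ is abelian.

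Let $Z$ be a component of $a^{-1}(O)$. It is a component of a general fiber of $Y\to W/B_1$, so $V$ is admissible for $\pi_1(Z)$. The map $Z\to O$ is onto, and is a fiber bundle over $O\setminus W_1$. A component of its fiber gives a finitely generated bounded normal subgroup of $\pi_1(Z)$ with abelian quotient. By Lemma \ref{adm}b), $\pi_1(Z)$ acts trivially. So $a(Z)$ is a point, a contradiction.

Thus $W$ maps onto a projective variety and carries a divisor which is ample on the general fiber. Hence $W$ is Moishezon, and the torus $A$ which it generates is an abelian variety. As $S$ is finite over $A/H$, it is projective.
\end{proof}

\begin{theorem}\label{single}
Let $\rho\in E^1_r(\Gamma,K)$ be non-integral, and let $G$ be the identity component of the Zariski closure of its image. There is a fibration $F:X\to S$ with $\dim S\leq\rk G\leq r$ such that $\rho$ factors through $\orb(F)$ and
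\[
H^1(\orb(F),\rho)=H^1(\Gamma,\rho).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{local} we may regard $\rho$ as an absolutely irreducible unbounded representation over a local field $L$. It is admissible. The group $G$ is reductive, and we enlarge $L$ so that it splits.

Let $F:X\to S$ be given by Proposition \ref{reduction} for the group $\GL_r$. As $\rho$ is unbounded, $\dim S>0$. The group of a general fiber is finitely generated, normal and bounded. By Proposition \ref{normal}, $\rho$ and all its cocycles factor through $\orb(F)$.

Let $X'$ be the finite Galois cover with group $\rho^{-1}(G)$. By Lemma \ref{adm}a), Proposition \ref{reduction} applies to $X'$ and $G$, and gives $X'\to S'$ with $\dim S'\leq\rk G$. The general fibers of this map have bounded monodromy, so $F$ contracts them. Hence $\dim S\leq\dim S'$.
\end{proof}

When $r=1$ the base orbifold is hyperbolic, since Lemma \ref{adm} prevents $\orb(F)$ from being virtually abelian.

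\subsection{The Green-Lazarsfeld set in rank $r$.}

We now prove the decomposition stated in the introduction. The generic points used below take the place of the characters attached in [De, \S3] to the metabelian quotient.

\begin{proof}
The absolutely irreducible homomorphisms $\Gamma\to\GL_r$ form a scheme $\mathcal R$ of finite type over $\Z$. The function $\dim H^1=\dim Z^1+\dim H^0-r$ is upper semicontinuous and bounded. So the sets $\mathcal R_k=\{\dim H^1\geq k\}$, $k\geq1$, are closed, and have finitely many irreducible components in all. Let $\mathcal C$ be a component of $\mathcal R_k$, with its reduced structure, and let $\xi$ be the representation at its generic point. It is defined over a finitely generated field.

Suppose that $\xi$ is not integral, and let $F$ be the fibration of Theorem \ref{single}. The representations which factor through $\orb(F)$ and satisfy $\dim H^1(\orb(F),\cdot)\geq k$ form a closed subset of $\mathcal R$. It contains $\xi$, hence $\mathcal C$. We take for the $F_i$ the fibrations obtained in this way. Inflation is injective, so each $F_i^*E^1_{r,k}(\orb(F_i),K)$ is contained in $E^1_{r,k}(\Gamma,K)$. Let $\Phi$ be the complement of their union.

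An element $\rho$ of $\Phi$ lies on a component $\mathcal C$ for which $\xi$ is integral. The ring $\Lambda$ generated by the traces of $\xi$ is then a finite field or an order in a number field. The traces of $\rho$, and so its conjugacy class, are determined by a homomorphism $\Lambda\to K$. The number of such homomorphisms is bounded independently of $K$. This gives $\nu$.

In positive characteristic the image of $\Lambda$ is finite. By Burnside's theorem, there are $g_1,\dots,g_{r^2}$ such that $\rho(g)$ is determined by the traces of the $\rho(gg_i)$. So $\rho$ has finite image.

In characteristic $0$, $\rho$ is integral, hence defined over $\overline\Q$. Every embedding $\overline\Q\to\C$ sends it to an element of the set $\Phi$ for $\C$, so we may assume $K=\C$. As $\Phi$ is finite and open in $E^1_{r,k}(\Gamma,\C)$, the point $\rho$ is isolated. We conclude as Simpson does for rigid representations [Si2]. Let $(E,\theta)$ be the Higgs bundle of $\rho$. For $|t|=1$, the Higgs bundles $(E,t\theta)$ have the same harmonic metric, and give a continuous family of irreducible representations $\rho_t$. By [Si2, Lemma 2.2], $H^1(\Gamma,\rho_t)$ is the Dolbeault cohomology of $(E,t\theta)$, whose dimension does not depend on $t$. So $\rho_t\simeq\rho$ for $t$ near $1$. Hence $(E,t\theta)\simeq(E,\theta)$ for some $t$ of infinite order. By [Si2, Lemma 4.1 and Corollary 4.2], $\rho$ underlies a polarized complex variation of Hodge structure.
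\end{proof}

\subsection{Examples.}

The first example completes the proof of the main theorem.

\begin{proposition}
For every $r$ there is a projective manifold $X$ such that, for every $K$, any finite family of fibrations with bases of dimension less than $r$ misses infinitely many elements of $E^1_r(\Gamma,K)$.
\end{proposition}

\begin{proof}
Let $C$ be a curve of genus $2$, with fundamental group $\pi$. Let $T$ be a simply connected projective manifold with a free action of the symmetric group $\mathfrak S_r$ [Se]. For $X=(C^r\times T)/\mathfrak S_r$ we have $\Gamma=\pi^r\rtimes\mathfrak S_r$.

A character $\chi\neq1$ of $\pi$ defines a monomial representation $\rho_\chi$ of rank $r$. These representations are irreducible and pairwise non-conjugate. They are exceptional by Shapiro's lemma, because $H^1(\pi,\chi)\neq0$.

Let $F:X\to S$ be a fibration with $\dim S<r$. A component of the preimage of a general fiber in $C^r\times T$ has dimension greater than $\dim T$, so it dominates one of the factors $C$. If $\rho_\chi$ factors through $F$, then $\chi$ is trivial on a subgroup of finite index which depends only on $F$. This holds for finitely many $\chi$.
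\end{proof}

On a finite cover these representations split into pull-backs from curves. The next ones do not. They are direct images of rank one local systems, a construction used by Simpson in [Si1].

\begin{proposition}\label{elliptic}
Let $r\geq2$, and suppose that $K$ is not algebraic over its prime field. Put $n=r$ in positive characteristic and $n=r-1$ in characteristic $0$. There are a projective manifold $X$ of dimension $n$ and a non-integral exceptional representation $\rho$ of rank at most $r$, with connected Zariski closure, which on no finite \'etale cover factors through a fibration with base of dimension less than $n$. In positive characteristic, $\rho$ is Zariski dense in $\GL_r$.
\end{proposition}

\begin{proof}
Let $E$ be an elliptic curve, and let $U$ be the variety of tuples $(x,z_1,\dots,z_r)$ of distinct points of $E$ with $z_1=0$. In characteristic $0$ we also fix $z_2$. Thus $\dim U=n$. The group $\pi_1(U)$ acts on $\Pi=\pi_1(E\setminus\{z_1,\dots,z_r\},x)$, which is free of rank $r+1$. The loops moving only $x$ induce the inner automorphisms.

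Choose roots of unity $\zeta_1,\dots,\zeta_r\neq1$ in $K$ with product $1$. In characteristic $0$, take them all equal to a primitive $r$-th root. Let $\tau$ be a character of $\Pi$ of finite order with value $\zeta_j$ around $z_j$. Let $\chi_0$ be a character of $\pi_1(E)$ with a transcendental value, and put $\chi=\chi_0\tau$. After replacing $U$ by a finite cover, $\pi_1(U)$ fixes $\chi$. It then acts on the space $Z^1$ of cocycles of $\Pi$ with values in $\chi$. This space has dimension $r+1$, and the coboundary $1-\chi$ is fixed.

\smallskip\noindent\emph{Compactification.}
A small loop around a divisor at infinity acts on $\Pi$ by a product of commuting Dehn twists. Each twisting curve $\delta$ encloses a cluster of colliding points, so $\chi(\delta)$ is a non-empty product of the $\zeta_j$. In characteristic $0$ this root of unity is not $1$, since $z_1$ and $z_2$ do not collide. In positive characteristic, translations have finite order. So in both cases a fixed power of $\delta$ is trivial in every affine action with linear part $\chi$, and the loop acts on $Z^1$ with finite order.

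In a normal crossing compactification of $U$, the local groups at infinity are generated by commuting loops of this kind, and fall into finitely many conjugacy classes. Their images in $\GL(Z^1)$ are finite. A finitely generated linear group is residually finite, so a further finite cover makes them trivial. The action on $Z^1$ then extends to a smooth projective compactification $X$ of that cover. Passing to a finite \'etale cover, we make its Zariski closure connected.

\smallskip\noindent\emph{The representation.}
Let $Z'\subset Z^1$ be minimal among the invariant subspaces strictly containing $K(1-\chi)$, and let $\rho$ be the dual of $Z'/K(1-\chi)$. It is irreducible on every subgroup of finite index. The inner automorphism of $g\in\Pi$ acts on cocycles by
\[
\theta\longmapsto\chi(g)\,\theta+\theta(g)\,(1-\chi),
\]
and it comes from $\pi_1(X)$ for $g$ in a normal subgroup $\Pi'$ of finite index. So the image of $\rho$ contains a homothety of transcendental ratio, and $\rho$ is not integral.

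If $K(1-\chi)$ had an invariant complement in $Z'$, the formula would show that each $\theta$ in it vanishes on $\Pi'$. In the affine action defined by $\theta$, the unique fixed point of $\Pi'$ would be fixed by $\Pi$, and $\theta$ would be a coboundary. So there is no complement, and $\rho$ is exceptional. The same holds on every finite \'etale cover.

\smallskip\noindent\emph{Absence of factorization.}
Suppose that, on such a cover, $\rho$ factors through a fibration with fibers of positive dimension. By Lemma \ref{local} and Proposition \ref{normal}, the group of a general fiber acts trivially on $Z'$. So there is a non-constant map from a smooth connected algebraic curve $C$ to $U$ such that $\pi_1(C)$ fixes $\chi$ and some cocycle $\theta$ which is not a coboundary. The surface
\[
P=\{(t,y)\in C\times E:\ y\neq z_j(t)\text{ for all }j\}
\]
has the section $y=x(t)$, so $\pi_1(P)=\Pi\rtimes\pi_1(C)$. The affine action $(\chi,\theta)$ extends to this group, with $\pi_1(C)$ acting trivially. Up to a character of finite order, its linear part $\hat\chi$ is the pull-back of $\chi_0$ by $y-x(t):P\to E$. By Proposition \ref{normal}, $\hat\chi$ is trivial on a general fiber of this map.

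But some $z_j-x$ is non-constant on $C$. The closure of a general fiber therefore crosses $\{y=z_j(t)\}$ transversally, and $\hat\chi$ takes the value $\zeta_j\neq1$ around the crossing. This is a contradiction.

Finally, in positive characteristic, Theorem \ref{single} shows that the Zariski closure has rank at least $r$. So $\rho$ has rank $r$. A connected irreducible subgroup of $\GL_r$ containing a maximal torus is $\GL_r$ itself.
\end{proof}

\section{Bibliography.}

\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[Ba] H. Bass, Groups of integral representation type. Pacific J. Math. 86 (1980), 15--51.

[BBT] B. Bakker, Y. Brunebarbe, J. Tsimerman, The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms. arXiv:2408.16441.

[Be] A. Beauville, Annulation du $H^1$ pour les fibr\'es en droites plats. Lecture Notes in Math. 1507 (1992), 1--15.

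[Br] Y. Brunebarbe, Hyperbolicity in presence of a large local system. arXiv:2207.03283.

[Ca] F. Campana, Ensembles de Green-Lazarsfeld et quotients r\'esolubles des groupes de K\"ahler. J. Algebraic Geom. 10 (2001), 599--622.

[CS] K. Corlette, C. Simpson, On the classification of rank-two representations of quasiprojective fundamental groups. Compositio Math. 144 (2008), 1271--1331.

[De] T. Delzant, Trees, valuations and the Green-Lazarsfeld set. Geom. Funct. Anal. 18 (2008), 1236--1250.

[DP] J.-P. Demailly, M. P\u aun, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold. Ann. of Math. 159 (2004), 1247--1274.

[Ey] P. Eyssidieux, Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe. Invent. Math. 156 (2004), 503--564.

[GL] M. Green, R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville. Invent. Math. 90 (1987), 389--407.

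[GS] M. Gromov, R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one. Publ. Math. IHES 76 (1992), 165--246.

[Ka] L. Katzarkov, Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications. arXiv:alg-geom/9402012.

[KS] N. Korevaar, R. Schoen, Global existence theorems for harmonic maps to non-locally compact spaces. Comm. Anal. Geom. 5 (1997), 333--387.

[LS] Y. Liu, A. Suciu, Twisted homology jump loci, twisted Alexander polynomials, and $\Sigma$-invariants. arXiv:2605.28595.

[Se] J.-P. Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$. Symposium internacional de topolog\'ia algebraica, Mexico (1958), 24--53.

[Si1] C. Simpson, The ubiquity of variations of Hodge structure. Proc. Sympos. Pure Math. 53 (1991), 329--348.

[Si2] C. Simpson, Higgs bundles and local systems. Publ. Math. IHES 75 (1992), 5--95.

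[Si3] C. Simpson, Subspaces of moduli spaces of rank one local systems. Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 361--401.

[Si4] C. Simpson, Lefschetz theorems for the integral leaves of a holomorphic one-form. Compositio Math. 87 (1993), 99--113.

[Tr] Q.-A. Tran, Rank two cohomology jump loci on projective varieties. arXiv:2610.36251.

[Ue] K. Ueno, Classification theory of algebraic varieties and compact complex spaces. Lecture Notes in Math. 439 (1975).

[Zu1] K. Zuo, Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds. Invent. Math. 118 (1994), 37--46.

[Zu2] K. Zuo, Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact K\"ahler manifolds. J. Reine Angew. Math. 472 (1996), 139--156.

\endgroup

\end{document}
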